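\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage{geometry}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{convention}[theorem]{Convention}

\DeclareMathOperator{\osc}{osc}
\newcommand{\NS}{{\sf NS}_{\omega_1}}
\newcommand{\fml}[1]{\ulcorner #1\urcorner}

\title{The Proper Forcing Axiom implies $2^{\aleph_0}\nrightarrow[\aleph_1]^2_{\aleph_0}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that under the Proper Forcing Axiom the pairs of reals can be colored with $\aleph_0$ colors in such a way that every uncountable set of reals receives all of them. In the presence of {\sf PFA}, and hence of Martin's Maximum, this decides a problem from the 1971 list of Erd\H{o}s and Hajnal.
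\end{abstract}

\section{Introduction.}

Ramsey's theorem has no analogue for uncountable sets of reals. Sierpi\'nski \cite{Si} showed this in 1933 by comparing the usual order of ${\mathbb R}$ with a well-order: on every uncountable set, the two orders agree on some pairs and disagree on others. It is natural to ask whether more than two colors can be made unavoidable in this way.

We write
$$\kappa\nrightarrow[\aleph_1]^2_\nu$$
if there is some $c\colon[\kappa]^2\to\nu$ such that $c\mbox{''}[H]^2=\nu$ for all uncountable $H\subset\kappa$. This statement gets stronger as $\kappa$ or $\nu$ increases. Sierpi\'nski's theorem says that $2^{\aleph_0}\nrightarrow[\aleph_1]^2_2$. Problem 15(a) of Erd\H{o}s and Hajnal \cite{EH} asks whether
\begin{eqnarray}\label{EHq}
2^{\aleph_0}\nrightarrow[\aleph_1]^2_3 .
\end{eqnarray}

\subsection{Three colors.}

The Continuum Hypothesis implies (\ref{EHq}), see \cite{EHR}. In {\sf ZFC}, Galvin and Shelah \cite{GS} obtained $\aleph_0$ colors which are unavoidable on sets of size $2^{\aleph_0}$, and Todor\v{c}evi\'c \cite{T87} proved that $\aleph_1\nrightarrow[\aleph_1]^2_{\aleph_1}$. On the other hand, Shelah \cite{Sh276} showed from large cardinals that (\ref{EHq}) may fail. He has recently obtained its failure in models in which the continuum is some $\aleph_m$, $m<\omega$, see \cite{Sh26}.

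Two {\sf ZFC} results come close to $\aleph_2\nrightarrow[\aleph_1]^2_{\aleph_0}$. Todor\v{c}evi\'c \cite{T94} proved the corresponding statement for triples in place of pairs. Todor\v{c}evi\'c and Zhang \cite{TZ} proved it for pairs, with $H$ restricted to those sets of order type $\omega_1$ which are stationary in their supremum. Neither restriction can simply be dropped, since under {\sf CH} every $c\colon[\omega_2]^2\to\omega$ has an uncountable homogeneous set by the Erd\H{o}s--Rado theorem.

\subsection{Forcing axioms.}

The Proper Forcing Axiom, {\sf PFA}, and Martin's Maximum, {\sf MM}, both imply that $2^{\aleph_0}=\aleph_2$. They settle many partition problems by producing uncountable homogeneous sets. We are not aware of any earlier result which decides (\ref{EHq}) from either of them.

The work of Asper\'o and Schindler \cite{AS} suggests a way to refute (\ref{EHq}) from {\sf MM}. Their conditions are finite sets of formulae which describe the object to be added, together with countable side conditions $X$. Their key requirement is that the part of the description which lies inside $X$ be generic over $X$, whatever has been said about objects outside of $X$. The resulting forcing preserves stationary subsets of $\omega_1$ and changes the cofinality of $\omega_2$. One might hope to add in the same way an uncountable subset of $\omega_2$ which omits a color.

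Everything then turns on how much a point outside of $X$ can restrict what happens inside of $X$. It turns out that the forcing axiom itself supplies an obstruction.

\subsection{The result.}

Let ${\sf PFA}(\omega_1)$ be the restriction of {\sf PFA} to posets of size at most $\aleph_1$. We prove:

\begin{theorem}\label{main}
Assume ${\sf PFA}(\omega_1)$. Then $\aleph_2\nrightarrow[\aleph_1]^2_{\aleph_0}$. Moreover, there is a single coloring which witnesses this for $\omega_2^V$ in every outer model with the same $\omega_1$.
\end{theorem}

The Bounded Proper Forcing Axiom, {\sf BPFA}, implies ${\sf PFA}(\omega_1)$. It also implies $2^{\aleph_0}=\aleph_2$ by a theorem of Moore \cite{Mo}. We thus get the following.

\begin{corollary}\label{cor}
Each of {\sf BPFA}, {\sf PFA}, and {\sf MM} implies $2^{\aleph_0}\nrightarrow[\aleph_1]^2_{\aleph_0}$, and in particular (\ref{EHq}).
\end{corollary}

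Under {\sf MM} this is optimal. The number of colors cannot be raised to $\aleph_1$, because {\sf MM} implies Chang's Conjecture, see \cite{FMS}. The domain cannot be raised to $\aleph_3=(2^{\aleph_0})^+$, by the Erd\H{o}s--Rado theorem.

We write our conditions as finite sets of formulae, in the style of \cite{AS}. We do not use its generic iterations or its absoluteness argument, as the one forcing we need is proper. We force an object which rules out uncountable sets omitting a color.

Our forcing is a variant of Baumgartner's forcing for adding a club with finite conditions \cite{Ba}. Families of clubs with small intersections go back to Abraham and Shelah \cite{AbSh}, and the effect of {\sf PFA} on colorings of $\omega_2$ was studied by Todor\v{c}evi\'c \cite{T91}. Lemma \ref{club} below is of a familiar kind and may well be folklore. What we believe to be new is Theorem \ref{general}, and with it Theorem \ref{main}. The tools in its proof are due to Todor\v{c}evi\'c: walks along $C$-sequences, oscillations of closed sets, and the use of the splitting level of two reals as a threshold. See \cite{T87} and \cite[Chap.\ 8]{T07}.

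The reader is expected to know Fodor's lemma and the definition of properness. No knowledge of walks is presupposed.

\section{Preliminaries.}

Intervals are always intervals of ordinals. We write $\NS$ for the nonstationary ideal on $\omega_1$. An ideal is $\sigma$-complete if it is closed under countable unions.

\begin{definition}
Let $\kappa$ be an ordinal. A {\em $C$-sequence on $\kappa$} is a sequence $\langle C_\zeta\colon 0<\zeta<\kappa\rangle$ such that $C_\zeta$ is closed and unbounded in $\zeta$ for limit $\zeta$, and $C_{\zeta+1}=\{\zeta\}$. It is {\em almost disjoint} iff $C_\zeta\cap C_\xi$ is finite whenever $\zeta\neq\xi$.
\end{definition}

Theorem \ref{main} will follow from the next two statements. The first one is a theorem of {\sf ZFC}.

\begin{theorem}\label{general}
Let $\langle C_\zeta\colon 0<\zeta<\kappa\rangle$ be an almost disjoint $C$-sequence on an ordinal $\kappa$, and let $\langle s_z\colon z<\kappa\rangle$ be a sequence of distinct elements of ${}^\omega2$. There is some $c\colon[\kappa]^2\to\omega$, defined in an absolute way from these two sequences, such that $c\mbox{''}[H]^2=\omega$ for all uncountable $H\subset\kappa$.
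\end{theorem}

\begin{lemma}\label{club}
Assume ${\sf PFA}(\omega_1)$. Let ${\cal E}$ be a family of at most $\aleph_1$ countable subsets of $\omega_1$, any two of which have finite intersection. Then there is a club $C\subset\omega_1$ such that $C\cap E$ is finite for all $E\in{\cal E}$.
\end{lemma}

{\sc Proof} of Theorem \ref{main} from Theorem \ref{general} and Lemma \ref{club}. We construct an almost disjoint $C$-sequence on $\omega_2$ by recursion. There is nothing to do at successor steps. If $\zeta$ has cofinality $\omega$, let $C_\zeta$ be any cofinal subset of $\zeta$ of order type $\omega$. It has finite intersection with each earlier $C_\xi$, as $C_\xi$ is bounded in $\zeta$.

If $\zeta$ has cofinality $\omega_1$, let $g\colon\omega_1\to\zeta$ be strictly increasing, continuous, and cofinal. The sets $g^{-1}\mbox{''}C_\xi$, $0<\xi<\zeta$, are countable and have pairwise finite intersections. Let $C$ be given by Lemma \ref{club} for this family, and put $C_\zeta=g\mbox{''}C$.

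Applied to Cohen forcing, ${\sf PFA}(\omega_1)$ gives $2^{\aleph_0}\geq\aleph_2$. Hence Theorem \ref{general} applies with $\kappa=\omega_2$. Its hypotheses remain true of the same two sequences in any outer model, and the coloring defined from them does not change. This yields the second part of Theorem \ref{main}. \hfill $\square$ (Theorem \ref{main})

\bigskip
Let us outline the proof of Theorem \ref{general}. To each $z<\kappa$ we attach closed sets $L_0(z)\subset L_1(z)\subset\ldots$ whose union is $z+1$. The color of $\{y,z\}$ is read off from the number of times that $L_k(y)$ and $L_k(z)$ alternate above their last common point, for a suitable $k$.

If $\kappa=\omega_1$, one can thin out an uncountable set so that the relevant sets $L_k(z)$ share their last point below some fixed ordinal. One then makes them alternate as often as one likes above that point. For larger $\kappa$ this is no longer possible. The sets $L_k(z)$ may accumulate towards smaller ordinals of cofinality $\omega_1$, and alternations which occur there cannot be prescribed.

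Almost disjointness solves this problem. It guarantees that the sets $L_k(z)$ have arbitrarily long gaps below any such ordinal (Lemma \ref{gaps}). This confines all alternations to finitely many intervals (Lemma \ref{charts}). We may then prescribe the number of alternations up to a constant factor, and that will be enough.

\section{The forcing.}

This section is devoted to the proof of Lemma \ref{club}. Let us fix ${\cal E}$ as in its statement.

\subsection{The definition of the forcing.}

We describe the desired club by formulae of the following three kinds.
\begin{align*}
\fml{\nu\in\dot C} & \quad\mbox{for }\nu<\omega_1\\
\fml{\dot C\cap(\mu,\nu]=\emptyset} & \quad\mbox{for }\mu<\nu<\omega_1\\
\fml{\dot C\cap E\subset e} & \quad\mbox{for }E\in{\cal E}\mbox{ and finite }e\subset E
\end{align*}
If $p$ is a finite set of formulae, let $a_p=\{\nu\colon\fml{\nu\in\dot C}\in p\}$. We let $p\in{\mathbb P}$ iff all formulae in $p$ are true when $\dot C$ is interpreted as $a_p$. The order of ${\mathbb P}$ is reverse inclusion. Clearly, ${\mathbb P}$ has size $\aleph_1$.

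\subsection{Some properties of the forcing.}

The following sets are dense in ${\mathbb P}$.
\begin{enumerate}
\item[(D.1)] For $\nu<\omega_1$, the set of all $p$ with $a_p\not\subset\nu$.
\item[(D.2)] For $0<\nu<\omega_1$, the set of all $p$ such that $\nu\in a_p$ or $\fml{\dot C\cap(\mu,\nu]=\emptyset}\in p$ for some $\mu<\nu$.
\item[(D.3)] For $E\in{\cal E}$, the set of all $p$ such that $\fml{\dot C\cap E\subset e}\in p$ for some $e$.
\end{enumerate}
For (D.1), add a point above $\nu$ and above all the sets mentioned in $p$. For (D.2), if $\nu\notin a_p$, use $\mu=\max((a_p\cap\nu)\cup\{0\})$. For (D.3), use $e=a_p\cap E$.

If a filter $G\subset{\mathbb P}$ meets these $\aleph_1$ many sets, then $C=\bigcup\{a_p\colon p\in G\}$ satisfies all formulae in $\bigcup G$. It is unbounded by (D.1), closed by (D.2), and has finite intersection with each $E\in{\cal E}$ by (D.3). It thus remains to see that ${\mathbb P}$ is proper.

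\subsection{The forcing is proper.}

Let $\chi$ be a sufficiently large regular cardinal, and let $X\prec H_\chi$ be countable with ${\cal E},{\mathbb P}\in X$. Write $\delta=X\cap\omega_1$. The following claim says that sets outside of $X$ cannot obstruct genericity over $X$.

\begin{claim}\label{room}
Let $0<l<\omega$, and let $\langle t_n\colon n<\omega\rangle\in X$ be a sequence of pairwise disjoint subsets of $\omega_1$ of size $l$. Let ${\cal F}\subset{\cal E}\setminus X$ be finite. Then some $t_n$ is disjoint from $\bigcup{\cal F}$.
\end{claim}

{\sc Proof.} Suppose not. Let $U\in X$ be a nonprincipal ultrafilter on $\omega$, and write $t_n(i)$ for the $i$-th element of $t_n$. There are $i<l$ and $E\in{\cal F}$ such that $\{n\colon t_n(i)\in E\}\in U$. Any two sets with this property have infinite intersection, so $E$ is the only element of ${\cal E}$ which has it. But then $E\in X$. \hfill $\square$ (Claim \ref{room})

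\bigskip
Now let $p\in{\mathbb P}\cap X$. All sets mentioned in $p$ are contained in $\delta$, so that $p^*=p\cup\{\fml{\delta\in\dot C}\}$ is a condition. We show that $p^*$ is $(X,{\mathbb P})$-generic. Let $D\in X$ be open dense, and let $q\leq p^*$ with $q\in D$. We need some $r\in D\cap X$ which is compatible with $q$.

Write $\bar q=q\cap X$, $\bar a=a_q\cap\delta$, and $l=|a_q\setminus\delta|$. Let ${\cal A}$ be the set of all $t\in[\omega_1]^l$ for which there is some $r\in D$ with $\bar q\subset r$ and $a_r=\bar a\cup t$. Then ${\cal A}\in X$ and $a_q\setminus\delta\in{\cal A}$. By elementarity, the minima of the elements of ${\cal A}$ are unbounded in $\omega_1$. Hence $X$ contains an $\omega$-sequence of pairwise disjoint elements of ${\cal A}$.

By Claim \ref{room} there is then some $t\in{\cal A}\cap X$ which is disjoint from every $E\in{\cal E}\setminus X$ mentioned in $q$. Let $r\in X$ witness that $t\in{\cal A}$. We verify that $q\cup r$ is a condition. Notice that $a_{q\cup r}=a_q\cup t$ and $a_{q\cup r}\cap\delta=a_r$.
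\begin{enumerate}
\item[(a)] The formulae in $r$, which include those in $\bar q$, only mention subsets and elements of $\delta$. So they are true of $a_{q\cup r}$.
\item[(b)] If $\fml{\dot C\cap(\mu,\nu]=\emptyset}\in q\setminus X$, then $\nu\geq\delta$. As $\delta\in a_q$, also $\mu\geq\delta$. So $t$ is disjoint from $(\mu,\nu]$.
\item[(c)] If $\fml{\dot C\cap E\subset e}\in q\setminus X$, then $E\notin X$. So $t$ is disjoint from $E$.
\end{enumerate}
Thus $q\cup r\in{\mathbb P}$, and ${\mathbb P}$ is proper. \hfill $\square$ (Lemma \ref{club})

\section{The coloring.}

We now prove Theorem \ref{general}. Let us fix $\kappa$, $\langle C_\zeta\colon 0<\zeta<\kappa\rangle$, and $\langle s_z\colon z<\kappa\rangle$ as in its statement.

\subsection{The definition of the coloring.}

For $z<\kappa$, let $L_0(z)=\{0,z\}$ and
$$L_{k+1}(z)=L_k(z)\cup\bigcup\{C_\zeta\cap(\mu,\zeta)\colon\mu<\zeta\mbox{ are consecutive elements of }L_k(z)\}.$$
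By induction on $k$, each $L_k(z)$ is a closed set with minimum $0$ and maximum $z$.

\begin{lemma}\label{reach}
If $\beta\leq z$ is a nonzero limit ordinal, then $\beta$ is a limit point of $L_k(z)$ for some $k$.
\end{lemma}

{\sc Proof.} Let $\zeta_k=\min(L_k(z)\setminus\beta)$. If $\zeta_k>\beta$, then $\beta$ lies between $\zeta_k$ and its predecessor in $L_k(z)$, and $C_{\zeta_k}$ meets $[\beta,\zeta_k)$. So $\zeta_{k+1}<\zeta_k$. Hence $\beta\in L_k(z)$ for some $k$. If $\beta$ is not a limit point of $L_k(z)$, then $L_{k+1}(z)$ contains a tail of $C_\beta$. \hfill $\square$ (Lemma \ref{reach})

\bigskip
Let $a$ and $b$ be closed sets of ordinals, each of which contains $0$ and has a maximum. Let $\osc(a,b)$ be the largest $n$ for which there are ordinals
$$\max(a\cap b)<x_1<y_1<\ldots<x_n<y_n$$
with $x_1,\ldots,x_n\in a$ and $y_1,\ldots,y_n\in b$. There is a largest such $n$. Indeed, choosing each term as small as possible gives a sequence which is at least as long as any other. This sequence is finite, as otherwise its supremum would be in $a\cap b$.

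\begin{lemma}\label{count}
Let $\rho\in a\cap b$. Suppose that $(a\cup b)\setminus(\rho+1)$ is covered by $t$ intervals, each of which is disjoint from $a$ or from $b$. Then $\rho=\max(a\cap b)$ and $2\cdot\osc(a,b)\leq t$.
\end{lemma}

{\sc Proof.} The first part is clear. If one of the intervals contained two terms of an alternating sequence, then it would contain two consecutive terms, and so it would meet both $a$ and $b$. \hfill $\square$ (Lemma \ref{count})

\bigskip
Fix a recursive $\pi\colon\omega\to\omega$ which takes every value infinitely often. For $y<z<\kappa$, let $\Delta(y,z)$ be the least $n$ with $s_y(n)\neq s_z(n)$, and write
$$\osc_k(y,z)=\osc(L_k(y),L_k(z)).$$

\begin{definition}\label{coloring}
Let $y<z<\kappa$. Suppose that there is some $k$ with $\osc_k(y,z)>\Delta(y,z)$, and take the least one. Let $j\geq1$ be such that
$$j!\leq\osc_k(y,z)<(j+1)!\,,$$
and put $c(\{y,z\})=\pi(j)$. If there is no such $k$, put $c(\{y,z\})=0$.
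\end{definition}

This definition is clearly absolute.

\subsection{Gaps.}

The next lemma is the only place in this section where almost disjointness is used.

\begin{lemma}\label{gaps}
Let $k<\omega$, and let $\theta$ be an ordinal of cofinality $\omega_1$. Let ${\cal I}$ be a $\sigma$-complete ideal on $\omega_1$, and let $S\subset\omega_1$ with $S\notin{\cal I}$. For $\alpha\in S$, let $z_\alpha<\kappa$ be such that $\theta\notin L_k(z_\alpha)$. Then there is some $\eta<\theta$ such that for all $\xi<\theta$,
$$\{\alpha\in S\colon L_k(z_\alpha)\cap(\eta,\xi]=\emptyset\}\notin{\cal I}.$$
\end{lemma}

{\sc Proof.} We argue by induction on $k$, simultaneously for all choices of the other data. Suppose that there is no such $\eta$. We may then build a strictly increasing continuous sequence $\langle\eta_\nu\colon\nu<\omega_1\rangle$, cofinal in $\theta$, such that for all $\nu$,
$$\{\alpha\in S\colon L_k(z_\alpha)\cap(\eta_\nu,\eta_{\nu+1}]=\emptyset\}\in{\cal I}.$$
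Let $D=\{\eta_\nu\colon\nu\mbox{ is a nonzero limit ordinal}\}$, a club in $\theta$.

By $\sigma$-completeness, for each $\nu<\omega_1$ there is some $y_\nu\in\{z_\alpha\colon\alpha\in S\}$ such that $L_k(y_\nu)$ meets $(\eta_\mu,\eta_{\mu+1}]$ for all $\mu<\nu$. As $L_k(y_\nu)$ is closed,
\begin{eqnarray}\label{contains}
D\cap\eta_\nu\subset L_k(y_\nu).
\end{eqnarray}
Since $L_k(y_\omega)$ is infinite, $k>0$.

Let us apply the inductive hypothesis to $k-1$, the ideal of countable sets, and the sequence $\langle y_\nu\colon\nu<\omega_1\rangle$. We get some $\eta<\theta$ such that for every $\xi<\theta$ there are uncountably many $\nu$ with
\begin{eqnarray}\label{misses}
L_{k-1}(y_\nu)\cap(\eta,\xi]=\emptyset.
\end{eqnarray}

Consider any $\xi<\theta$ for which $D\cap(\eta,\xi]$ is infinite. Pick $\nu$ such that (\ref{misses}) holds and $\eta_\nu>\xi$. By (\ref{contains}), $y_\nu>\eta$. Hence by (\ref{misses}) there are consecutive elements $\mu\leq\eta$ and $\zeta(\xi)>\xi$ of $L_{k-1}(y_\nu)$. By (\ref{contains}) and the definition of $L_k(y_\nu)$,
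$$D\cap(\eta,\xi]\subset C_{\zeta(\xi)}.$$

For any two such $\xi$, the corresponding sets $C_{\zeta(\xi)}$ have infinite intersection. As the $C$-sequence is almost disjoint, $\zeta=\zeta(\xi)$ does not depend on $\xi$. Therefore $\zeta\geq\theta$ and $D\setminus(\eta+1)\subset C_\zeta$. It follows that $\theta=\zeta$ or $\theta\in C_\zeta\cap(\eta,\zeta)$. In both cases $\theta\in L_k(y_\nu)$ for any $\nu$ picked as above, which contradicts our hypothesis. \hfill $\square$ (Lemma \ref{gaps})

\subsection{Charts.}

Let $H\subset\kappa$ be uncountable. We aim to see that $c$ takes every value on $[H]^2$. We may assume that $H$ has order type $\omega_1$. Let $\gamma=\sup H$.

\begin{convention}
For each $\theta\leq\gamma$ of cofinality $\omega_1$ we fix a strictly increasing continuous sequence $\langle\theta[\alpha]\colon\alpha<\omega_1\rangle$ which is cofinal in $\theta$. We also fix a strictly increasing sequence $\langle z_\alpha\colon\alpha<\omega_1\rangle$ of elements of $H$ with $z_\alpha\geq\gamma[\alpha]$ for all $\alpha$. When $k$ is understood, we write $a_\alpha=L_k(z_\alpha)$.
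\end{convention}

\begin{definition}
Let $k<\omega$ and $S\subset\omega_1$. A {\em chart} for $S$ at level $k$ is a finite sequence of ordinals
$$\rho\leq\eta_p<\theta_p\leq\ldots\leq\eta_1<\theta_1\leq\eta_0<\theta_0=\gamma$$
such that each $\theta_i$ has cofinality $\omega_1$ and, writing $W_i=(\eta_i,\theta_i)$, for all $\alpha\in S$ we have that
$$\rho\in a_\alpha\quad\mbox{and}\quad a_\alpha\setminus(\rho+1)\subset W_0\cup\ldots\cup W_p.$$
We call the intervals $W_i$ the {\em windows} of the chart.
\end{definition}

If $\alpha\in S$, then $\theta_i\notin a_\alpha$. As $a_\alpha$ is closed, $a_\alpha\cap W_i$ is therefore bounded in $\theta_i$.

Given a chart, the symbols $\vec\xi$, $\vec\xi'$, etc.\ will denote tuples $\langle\xi_i\colon i\leq p\rangle$ with $\eta_i\leq\xi_i<\theta_i$. They are compared coordinatewise. For $Y\subset S$ let
$$Y(\vec\xi,\vec\xi')=\{\alpha\in Y\colon a_\alpha\cap(\xi_i,\xi'_i]=\emptyset\mbox{ for all }i\leq p\}.$$
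We say that $Y$ {\em pauses at} $\vec\xi$ iff $Y(\vec\xi,\vec\xi')$ is stationary for every $\vec\xi'$. If $Y$ pauses at $\vec\xi$, then it pauses at every larger tuple.

We also need a way to keep track of gaps while thinning out. Let ${\cal I}$ be a $\sigma$-complete ideal on $\omega_1$, and let $\eta<\theta$, where $\theta$ has cofinality $\omega_1$. Define
$${\cal I}[\eta,\theta]=\{Y\subset\omega_1\colon\exists\xi<\theta\ \{\alpha\in Y\colon a_\alpha\cap(\eta,\xi]=\emptyset\}\in{\cal I}\}.$$
This is a $\sigma$-complete ideal which contains ${\cal I}$, as countably many witnesses $\xi$ may be replaced by their supremum. The conclusion of Lemma \ref{gaps} says that $S\notin{\cal I}[\eta,\theta]$. It remains true if $\eta$ is increased.

\begin{lemma}\label{pause}
Given a chart for $S$, every stationary $Y\subset S$ pauses at some $\vec\xi$.
\end{lemma}

{\sc Proof.} Let ${\cal J}_0=\NS$. Using Lemma \ref{gaps}, successively pick $\xi_i\in[\eta_i,\theta_i)$ for $i\leq p$ such that $Y\notin{\cal J}_{i+1}={\cal J}_i[\xi_i,\theta_i]$. Unravelling the definition of ${\cal J}_{p+1}$ shows that $Y$ pauses at $\vec\xi$. \hfill $\square$ (Lemma \ref{pause})

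\begin{lemma}\label{charts}
Let $k<\omega$, and let $S\subset\omega_1$ be a stationary set of nonzero limit ordinals. There is a stationary $S'\subset S$ for which one of the following holds.
\begin{enumerate}
\item[(A)] There are a chart for $S'$ at level $k$, some $w\leq p$, and a $\sigma$-complete ideal ${\cal I}\supset\NS$ with $S'\notin{\cal I}$, such that
\begin{enumerate}
\item[(A.1)] $\theta_w[\alpha]$ is a limit point of $a_\alpha$ for all $\alpha\in S'$, and
\item[(A.2)] every $Y\subset S'$ with $Y\notin{\cal I}$ pauses at $\vec\eta=\langle\eta_i\colon i\leq p\rangle$.
\end{enumerate}
\item[(B)] The set $\{\osc_k(z_\alpha,z_\beta)\colon\alpha<\beta\mbox{ are in }S'\}$ is finite.
\end{enumerate}
If $\gamma[\alpha]$ is a limit point of $a_\alpha$ for all $\alpha\in S$, then (A) can be arranged.
\end{lemma}

{\sc Proof.} We construct the windows from the top down. At the beginning of step $i$ we will have an ordinal $\theta_i$ of cofinality $\omega_1$, a $\sigma$-complete ideal ${\cal I}_i\supset\NS$, and a set $S_i\subset S$ with $S_i\notin{\cal I}_i$, such that
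\begin{eqnarray}\label{invariant}
a_\alpha\setminus\theta_i\subset W_0\cup\ldots\cup W_{i-1}\quad\mbox{for all }\alpha\in S_i.
\end{eqnarray}
In particular, $\theta_i\notin a_\alpha$ for $\alpha\in S_i$. The index $w$ will be defined at most once during the construction, and ${\cal I}_i=\NS$ as long as this has not happened. We start with $\theta_0=\gamma$, ${\cal I}_0=\NS$, and $S_0=S$.

The first half of step $i$ produces $\eta_i<\theta_i$, an ideal ${\cal I}_{i+1}$, and a set $T\subset S_i$ with $T\notin{\cal I}_{i+1}$. Let $R$ be the set of all $\alpha\in S_i$ such that $\theta_i[\alpha]$ is a limit point of $a_\alpha$.

\medskip
\noindent{\it Case} 1. The index $w$ is not yet defined, and $R$ is nonstationary.

For each $\alpha\in S_i\setminus R$ there is some $\nu<\alpha$ with $a_\alpha\cap(\theta_i[\nu],\theta_i[\alpha])=\emptyset$. Fodor's lemma gives a stationary $T\subset S_i$ and some $\eta_i<\theta_i$ such that
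\begin{eqnarray}\label{fodor}
a_\alpha\cap(\eta_i,\theta_i[\alpha])=\emptyset\quad\mbox{for all }\alpha\in T.
\end{eqnarray}
Let ${\cal I}_{i+1}=\NS$.

\medskip
\noindent{\it Case} 2. Otherwise.

If $w$ is not yet defined, put $w=i$ and $T=R$. If $w$ was defined earlier, put $T=S_i$. Either way, $T\notin{\cal I}_i$. By Lemma \ref{gaps} we may pick $\eta_i<\theta_i$ such that $T\notin{\cal I}_i[\eta_i,\theta_i]$. Let ${\cal I}_{i+1}={\cal I}_i[\eta_i,\theta_i]$.

\medskip
The second half of step $i$ is the same in both cases. For $\alpha\in T$ let $m(\alpha)=\max(a_\alpha\cap[0,\eta_i])$. Let $\theta\leq\eta_i$ be least such that
$$\{\alpha\in T\colon m(\alpha)\leq\theta\}\notin{\cal I}_{i+1}.$$
If $\{\alpha\in T\colon m(\alpha)=\theta\}\notin{\cal I}_{i+1}$, then we call this set $S'$, put $\rho=\theta$ and $p=i$, and stop. By (\ref{invariant}) we have produced a chart for $S'$.

If not, then $S_{i+1}=\{\alpha\in T\colon m(\alpha)<\theta\}$ is not in ${\cal I}_{i+1}$. By the minimality of $\theta$ and by $\sigma$-completeness, $\theta$ is a limit ordinal of uncountable cofinality and $m\mbox{''}S_{i+1}$ is cofinal in $\theta$. So $\theta$ has cofinality $\omega_1$. We put $\theta_{i+1}=\theta$. For $\alpha\in S_{i+1}$, the set $a_\alpha$ is disjoint from $[\theta_{i+1},\eta_i]$, so that (\ref{invariant}) holds for $i+1$.

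As the $\theta_i$ are strictly decreasing, the construction stops after finitely many steps.

Suppose first that $w$ gets defined. This happens with $w=0$ under the hypothesis in the last sentence of the lemma. Let ${\cal I}={\cal I}_{p+1}$. Then (A.1) is clear. To see (A.2), let $Y\subset S'$ with $Y\notin{\cal I}$, and fix $\vec\xi'$. Unravelling the definitions of ${\cal I}_{p+1},\ldots,{\cal I}_{w+1}$, we get that for stationarily many $\alpha\in Y$,
$$a_\alpha\cap(\eta_i,\xi_i']=\emptyset\quad\mbox{whenever }w\leq i\leq p.$$
By (\ref{fodor}), all but countably many of these $\alpha$ satisfy the same for all $i<w$. Hence $Y$ pauses at $\vec\eta$.

Now suppose that $w$ never gets defined, so that (\ref{fodor}) holds on $S'$ for all $i\leq p$. Intersecting $S'$ with a club, we may assume that $a_\alpha\cap W_i\subset\theta_i[\beta]$ whenever $\alpha<\beta$ are in $S'$ and $i\leq p$. For such $\alpha<\beta$, the part of $W_i$ below $\theta_i[\beta]$ is disjoint from $a_\beta$, and the rest of $W_i$ is disjoint from $a_\alpha$. Lemma \ref{count} gives $\osc_k(z_\alpha,z_\beta)\leq p+1$. Thus (B) holds. \hfill $\square$ (Lemma \ref{charts})

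\subsection{All colors appear.}

By Lemma \ref{reach} there are some $k_0<\omega$ and a stationary set of nonzero limit ordinals $\alpha$ such that $\gamma[\alpha]$ is a limit point of $L_{k_0}(z_\alpha)$. Starting from this set, let us apply Lemma \ref{charts} for $k=0,1,\ldots$ in turn, each time to the set produced by the previous application, until we obtain (A). This happens for some $k\leq k_0$.

We now fix this $k$, together with the resulting set $S$, its chart, the index $w$, and the ideal ${\cal I}$. As (B) held at all lower levels, there is some $M<\omega$ such that
\begin{eqnarray}\label{low}
\osc_{k'}(z_\alpha,z_\beta)\leq M\quad\mbox{for all }k'<k\mbox{ and all }\alpha<\beta\mbox{ in }S.
\end{eqnarray}

For $t\in{}^{<\omega}2$ let $S_t=\{\alpha\in S\colon t\subset s_{z_\alpha}\}$. Remove from $S$ all those $S_t$ which are in ${\cal I}$. What is left is not in ${\cal I}$ and is hence uncountable. So it contains two ordinals whose reals agree up to $M$. If $t$ is the longest common initial segment of these two reals, then $t$ has length $m\geq M$, and neither $S^0=S_{t^\frown0}$ nor $S^1=S_{t^\frown1}$ is in ${\cal I}$. We have that
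\begin{eqnarray}\label{delta}
\Delta(z_\alpha,z_\beta)=m\quad\mbox{for all }\alpha\in S^0\mbox{ and }\beta\in S^1\mbox{ with }\alpha<\beta.
\end{eqnarray}

\begin{claim}\label{rounds}
For every $n\geq1$ there are $\alpha\in S^0$ and $\beta\in S^1$ with $\alpha<\beta$ and
$$n\leq\osc_k(z_\alpha,z_\beta)\leq(p+1)(n+1).$$
\end{claim}

{\sc Proof.} We construct stationary sets $Y_j\subset S$ and tuples $\vec\xi^{\,0}\leq\vec\xi^{\,1}\leq\ldots$ such that $Y_j$ pauses at $\vec\xi^{\,j}$. For $j\geq1$ and $i\leq p$ we will write
$$I^j_i=(\xi^{j-1}_i,\xi^j_i].$$

Let $Y_0=S^1$ and $\vec\xi^{\,0}=\vec\eta$. Then $Y_0$ pauses at $\vec\xi^{\,0}$ by (A.2). Now let $j\geq1$. Put
$$Z=S^0\ \mbox{ if }j=1,\qquad Z=Y_{j-2}(\vec\xi^{\,j-2},\vec\xi^{\,j-1})\ \mbox{ if }j\geq2.$$
The set $Z$ is stationary. By (A.1), for all but countably many $\alpha\in Z$ there is some $\nu<\alpha$ such that $a_\alpha$ meets $(\xi^{j-1}_w,\theta_w[\nu]]$. By Fodor's lemma, a single $\nu$ works for all $\alpha$ in some stationary $Y_j\subset Z$. By Lemma \ref{pause} we may pick $\vec\xi^{\,j}\geq\vec\xi^{\,j-1}$ such that $\xi^j_w\geq\theta_w[\nu]$ and $Y_j$ pauses at $\vec\xi^{\,j}$.

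We have that $Y_j\subset S^0$ for odd $j$ and $Y_j\subset S^1$ for even $j$. Also, $Y_j\subset Y_{j-2}$ for $j\geq2$. Hence if $\alpha\in Y_j$ and $1\leq l\leq j$, then
\begin{enumerate}
\item[(i)] $a_\alpha$ meets $I^l_w$ if $j-l$ is even, and
\item[(ii)] $a_\alpha$ is disjoint from all $I^l_i$, $i\leq p$, if $j-l$ is odd.
\end{enumerate}

Now pick
$$\alpha\in Y_{2n-1}(\vec\xi^{\,2n-1},\vec\xi^{\,2n}).$$
Let $\vec\xi^{\,*}\geq\vec\xi^{\,2n}$ be such that $a_\alpha\cap(\xi^*_i,\theta_i)=\emptyset$ for all $i\leq p$. Then pick $\beta>\alpha$ with
$$\beta\in Y_{2n}(\vec\xi^{\,2n},\vec\xi^{\,*}).$$
Each window $W_i$ is the union of the $2n+2$ intervals
$$I^1_i,\ I^2_i,\ \ldots,\ I^{2n}_i,\ (\xi^{2n}_i,\xi^*_i],\ (\xi^*_i,\theta_i).$$
By (ii) and by the choice of $\alpha$, $\vec\xi^{\,*}$, and $\beta$, the first, third, fifth, etc.\ of these are disjoint from $a_\beta$, and the others are disjoint from $a_\alpha$. Lemma \ref{count} then gives $\max(a_\alpha\cap a_\beta)=\rho$ and $\osc_k(z_\alpha,z_\beta)\leq(p+1)(n+1)$.

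By (i), $a_\alpha$ meets $I^1_w,I^3_w,\ldots,I^{2n-1}_w$, and $a_\beta$ meets $I^2_w,I^4_w,\ldots,I^{2n}_w$. All these intervals lie above $\rho$. So $\osc_k(z_\alpha,z_\beta)\geq n$. \hfill $\square$ (Claim \ref{rounds})

\bigskip
Finally, let $\ell<\omega$ be any color. Pick $j$ such that $\pi(j)=\ell$, $j!>m$, and $j\geq2(p+1)$. Let $\alpha<\beta$ be given by Claim \ref{rounds} for $n=j!$. Then
$$m<j!\leq\osc_k(z_\alpha,z_\beta)\leq2(p+1)\cdot j!<(j+1)!\,.$$
By (\ref{low}) and (\ref{delta}), $k$ is the least level at which the oscillation of $z_\alpha$ and $z_\beta$ exceeds $\Delta(z_\alpha,z_\beta)$. Therefore $c(\{z_\alpha,z_\beta\})=\pi(j)=\ell$ by Definition \ref{coloring}. As $z_\alpha,z_\beta\in H$, we are done. \hfill $\square$ (Theorem \ref{general})

\section{Open questions.}

The forcing axiom entered our argument only through Lemma \ref{club} and the failure of {\sf CH}. We do not know whether Todor\v{c}evi\'c's Open Coloring Axiom already implies $\aleph_2\nrightarrow[\aleph_1]^2_{\aleph_0}$.

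Our coloring is shown to be complicated on squares only. In Lemma \ref{charts} it was important that both members of a pair come from the same family, so that the construction ends in a common point $\rho$. Does {\sf PFA} imply that there is some $c\colon\omega_2\times\omega_2\to\omega$ which takes all values on every product of two uncountable sets?

Theorem \ref{general} applies to any $\kappa\leq2^{\aleph_0}$, but the recursion in the proof of Theorem \ref{main} stops at $\omega_2$. We do not know whether ${\sf PFA}(\omega_1)$ implies (\ref{EHq}) when the continuum is larger than $\aleph_2$.

\end{document}
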